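\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\title{The travelling salesman problem on the randomly weighted hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\TSP}{\mathrm{TSP}}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of the $d$-dimensional hypercube independent uniform weights from $[0,1]$. We prove that with high probability the cheapest Hamilton cycle has weight $(\tau+o(1))2^d/d$, where $\tau=2.0415\ldots$ is the limit of the same problem on the complete graph. The result extends to a large class of Cartesian products, including high-dimensional grids and tori with arbitrary even side lengths.
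\end{abstract}

\section{Introduction}

Optimisation on randomly weighted graphs is a classical meeting point of Combinatorics, Probability and Statistical Physics. Each edge $e$ of a graph $G$ receives an independent weight $w(e)$, uniform in $[0,1]$, and one asks for the least total weight of a subgraph of a given kind. In this paper we study $\TSP(G)$, the least weight of a Hamilton cycle of $G$.

For the complete graph $K_n$ the basic questions have exact answers. The minimum spanning tree has weight tending to $\zeta(3)$, by a theorem of Frieze \cite{F85}. The minimum perfect matching has weight tending to $\zeta(2)/2$, by the work of Aldous \cite{A01}. For Hamilton cycles, W\"astlund \cite{W10} confirmed a prediction of M\'ezard and Parisi \cite{MP} and of Krauth and M\'ezard \cite{KM} by showing that $\TSP(K_n)$ converges in probability to
\[
\tau=\frac12\int_0^\infty y(x)\,dx=2.0415\ldots,
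\]
where $y=y(x)>0$ solves $(1+x/2)e^{-x}+(1+y/2)e^{-y}=1$.

What should the answer be on a sparse graph? Suppose that $G$ has $N$ vertices and is $d$-regular, with $d$ large. After rescaling, the cheap edges around a vertex look as they do in a complete graph. Hence, if the problem is local, the optimum should be $N/d$ times the constant of $K_n$. The standard test case is the hypercube $Q^d$, whose vertex set is $\{0,1\}^d$ and whose edges join vectors differing in one coordinate. Penrose \cite{Pen} proved that its minimum spanning tree has weight $(\zeta(3)+o(1))2^d/d$. Beveridge, Frieze and McDiarmid \cite{BFM} obtained the corresponding formula for regular graphs with mild expansion, and Frieze and Johansson \cite{FJ} conjectured its analogue for perfect matchings in regular bipartite graphs.

For Hamilton cycles in $Q^d$, to our knowledge, even the order of magnitude of the optimum was not known. The closest results concern the random subgraph $Q^d_p$. Condon, Espuny D\'iaz, Gir\~ao, K\"uhn and Osthus \cite{CEGKO} proved that its threshold for Hamiltonicity is $p=1/2$, and their theorem on randomly perturbed subgraphs of the cube can be used to show that $\TSP(Q^d)=o(2^d)$. Anastos, Diskin, Erde, Kang, Krivelevich and Lichev \cite{ADEKKL} showed that for $p=C(\varepsilon)/d$ there is typically a cycle through $(1-\varepsilon)2^d$ vertices. Such a cycle has weight $O_\varepsilon(2^d/d)$, but it is not spanning. Our main result determines both the order and the constant.

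\begin{theor}\label{thm:cube}
As $d\to\infty$, the random variable $d\,2^{-d}\,\TSP(Q^d)$ converges to $\tau$ in $L^1$, and hence in probability.
\end{theor}

We prove a more general statement. For $C\ge2$, call a Cartesian product $G=G_1\bx\cdots\bx G_d$ a \emph{$C$-product of dimension $d$} if the following hold. Every $G_i$ is connected and has at least two vertices. Every $G_i$ is a path, a cycle, or a graph with at most $C$ vertices. At least $d/C$ of the $G_i$ have a perfect matching.

\begin{theor}\label{thm:main}
For all $C\ge2$ and $\varepsilon>0$ there is $d_0$ with the following property. If $G$ is a $C$-product of dimension $d\ge d_0$, with $N$ vertices and average degree $D$, then $G$ is Hamiltonian and
\[
\E\left|\frac DN\,\TSP(G)-\tau\right|\le\varepsilon .
\]
\end{theor}

Theorem \ref{thm:cube} is the case $G_i=K_2$. For even $L\ge4$ we also get $\TSP(\mathbb Z_L^d)=(\tau+o(1))L^d/(2d)$ as $d\to\infty$. This estimate is uniform in $L$, so one may let $L\to\infty$ first. In this sense the mean field value is exact for the lattice $\mathbb Z^d$ in the limit of high dimension. In the unweighted setting, Hamiltonicity of high-dimensional products of regular graphs was established recently in \cite{Prod}.

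The difficulty lies in the upper bound. Local arguments give a spanning collection of about $\varepsilon N$ paths with the right weight, and these paths must be joined at cost $o(N/d)$. An edge chosen without regard to its weight has constant expected cost, so we can afford only $o(N/d)$ such edges. Moreover, $N$ is at least exponential in $d$, so even very unlikely local defects do occur, and all of them must be repaired. We deal with both problems by running independent copies of one construction in parallel layers of the product.

\section{Notation}

We write $|\Gamma|$ for the number of vertices of a graph $\Gamma$. For a set of edges $F$ we write $|F|$ for its size and $w(F)$ for its total weight. Weights are always independent and uniform in $[0,1]$. An event holds \emph{whp} if its probability tends to $1$. For $s\in Q^b$ we put $\chi(s)=(-1)^{s_1+\dots+s_b}$, and we call $T\subseteq Q^b$ \emph{balanced} if $\sum_{s\in T}\chi(s)=0$. A \emph{pairing} of a set is a partition of it into pairs, which need not be edges.

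A \emph{$2$-matching} is a set of edges with maximum degree at most $2$. A \emph{forest} of $\Gamma$ always means a collection of vertex-disjoint oriented paths of $\Gamma$ that cover all the vertices; one-vertex paths are allowed. The first vertex of a path is a \emph{source}, the last one is a \emph{sink}, and both are \emph{ends}. If $v\to u$ is an arc of a forest, then $v$ is the \emph{predecessor} of $u$.

\section{Auxiliary results}

\subsection{Probabilistic tools}

We use the inequalities of Hoeffding and of Efron and Stein, together with the following simple bound.

\begin{lemma}\label{lem:tail}
If the probabilities of some independent events sum to at most $\mu$, then at least $k$ of them occur with probability at most $\mu^k$.
\end{lemma}
\begin{proof}
Take a union bound over all $k$-sets of events.
\end{proof}

We also need three known results on complete graphs.

\begin{theorem}\label{thm:known}
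\leavevmode
\begin{enumerate}[$(i)$]
\item \emph{(W\"astlund \cite{W10})} $\TSP(K_n)\to\tau$ in probability.
\item \emph{(Frieze \cite{F04})} Whp the least weight of a $2$-factor of $K_n$ is $\TSP(K_n)-o(1)$.
\item \emph{(Linusson and W\"astlund \cite{LW}; Nair, Prabhakar and Sharma \cite{NPS})} With independent exponential weights of mean $1$, the expected least weight of a perfect matching of $K_{n,n}$ is $\sum_{i\le n}i^{-2}<2$.
\end{enumerate}
\end{theorem}

\subsection{Properties of randomly weighted graphs}

Following W\"astlund \cite{W09}, we consider a relaxation in which missing edges are penalised. For $\theta>0$ and a graph $\Gamma$ with $n$ vertices and average degree $D$, let
\[
\Phi_\theta(\Gamma)=\frac1n\min\bigl\{D\,w(F)+\theta(n-|F|):\ F\text{ is a $2$-matching of }\Gamma\bigr\}.
\]
A Hamilton cycle is a $2$-matching with $n$ edges, so
\begin{equation}\label{eq:relax}
\Phi_\theta(\Gamma)\le \frac Dn\,\TSP(\Gamma).
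\end{equation}
Call an edge \emph{cheap} if $Dw(e)\le\theta$. The optimal $2$-matching uses only cheap edges. The next lemma says that the relaxation is local. Its proof uses local improvements, in the manner of Nguyen and Onak \cite{NO}.

\begin{lemma}\label{lem:local}
For every $\theta>0$ there is a number $\tau_\theta$ with the following property. Let $\Gamma$ be either $K_n$ with $n\to\infty$, or a product of $d\to\infty$ graphs all of whose degrees lie between $1$ and a constant $C$. Then:
\begin{enumerate}[$(P1)$]
\item $\Phi_\theta(\Gamma)\to\tau_\theta$ in $L^2$;
\item the expected number of cycles in the optimal $2$-matching is $o(|\Gamma|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n=|\Gamma|$. In a product, the degree of a uniformly random vertex is a sum of $d$ independent variables with values in $[1,C]$, and the degrees of adjacent vertices differ by at most $C$. So in both cases, whp all vertices within a fixed distance of a random vertex $v$ have degree $(1+o(1))D$.

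Explore the cheap edges from $v$ by breadth first search, marking each edge $e$ with $Dw(e)$. Each explored vertex has asymptotically a Poisson$(\theta)$ number of new neighbours, and each pair of discovered vertices spans a further cheap edge with probability at most $\theta/D$. Hence, for each fixed radius, the marked cheap ball around $v$ converges in total variation to the corresponding ball of a Poisson$(\theta)$ Galton--Watson tree with independent uniform marks in $[0,\theta]$. In particular, for fixed $j$, the expected number of vertices on cheap cycles of length at most $j$ is $o(n)$. A $2$-matching has at most $n/j$ longer cycles, and $(P2)$ follows.

Define the \emph{profit} of $F$ by $\pi(F)=\sum_{e\in F}(\theta-Dw(e))$, so that $\Phi_\theta=\theta-\frac1n\max\pi$. Resampling one weight changes $\max\pi$ by at most $\theta$, and changes it at all with probability at most $2\theta/D$. The Efron--Stein inequality gives $\mathrm{Var}(\Phi_\theta)\le\theta^3/n$. It remains to show that $\E\Phi_\theta$ has a limit which does not depend on the sequence of graphs.

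Fix $\varepsilon>0$. From the graph of cheap edges delete all edges at vertices of degree greater than a constant $\Lambda$, and call the result $\Gamma'$. The cheap degrees are binomial with bounded means. So if $\Lambda$ is large, the deletion lowers the expected maximum profit by at most $\varepsilon n$. Let $F^*$ be optimal in $\Gamma'$, and put $j=\lceil\theta/\varepsilon\rceil$ and $r=4j$. Given a $2$-matching $F$ of $\Gamma'$, let $\mathrm{gain}(v)\ge0$ be the largest increase in profit that can be obtained by changing $F$ inside the ball of radius $r$ around $v$ in $\Gamma'$. We claim that
\begin{equation}\label{eq:gain}
\sum_v \mathrm{gain}(v)\ge\tfrac14\bigl(\pi(F^*)-\pi(F)-\varepsilon n\bigr).
\end{equation}
At every vertex, pair as many edges of $F\setminus F^*$ as possible with edges of $F^*\setminus F$. This splits $F\triangle F^*$ into alternating trails, open or closed. Discard every $j$th edge of $F^*$ along each trail. The discarded edges have total profit at most $\theta n/j\le\varepsilon n$, and the remaining pieces have at most $r$ edges each. A piece $S$ contains all edges paired with its $F^*$-edges, so $F\triangle S$ is a $2$-matching. The gains of the pieces sum to at least $\pi(F^*)-\pi(F)-\varepsilon n$, and a vertex lies on at most four pieces. This proves \eqref{eq:gain}.

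Now start with $F=\emptyset$ and repeat the following round. Give the vertices fresh independent uniform labels. Each vertex whose label is the smallest within distance $2r$ makes the best change in its ball; this change is almost surely unique. The balls concerned are disjoint, and each vertex acts with probability at least $(\Lambda+1)^{-2r}$. By \eqref{eq:gain}, after a bounded number of rounds the expected profit is within $2\varepsilon n$ of $\E\pi(F^*)$.

The profit of the resulting edges at a vertex is a bounded function of its marked and labelled cheap ball of some fixed radius. Therefore the expected profit per vertex converges to a number determined by the Galton--Watson tree. This number is the same for complete graphs and for products. Letting $\varepsilon\to0$ proves $(P1)$.
\end{proof}

The next fact is known (see \cite{W09}, and \cite{A92} for matchings). We include a short deduction from Theorem \ref{thm:known}.

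\begin{lemma}\label{lem:tau}
We have $\tau_\theta\le\tau$ for all $\theta$, and $\tau_\theta\to\tau$ as $\theta\to\infty$.
\end{lemma}

\begin{proof}
The inequality follows from \eqref{eq:relax} applied to $K_n$. Let $\theta$ be large, $\eta=\theta^{-1/4}$ and $t=\lfloor\sqrt\theta\rfloor$. Take two independent uniform weightings $w',w''$ of $K_n$. The variable $\min\{w'(e)/(1-\eta),\,w''(e)/\eta\}$ stochastically dominates a uniform one, so we may assume that it is at least $w(e)$ for every $e$.

Take the optimal $2$-matching for $w'$, delete an edge of each cycle, and orient the paths. Whp this gives a forest $F$ with $w'(F)\le\tau_\theta+o(1)$ and with at most $3n/\theta$ paths. Fix at least $n/3$ vertex-disjoint arcs of $F$ which avoid all ends and their $F$-neighbours. Each sink $s$ in turn reserves, among those of these arcs that are still unreserved, the $t$ arcs $v\to u$ with the least values of $w''(su)$. It chooses among at least $n/4$ arcs, so the largest of its $t$ values has expectation at most $4t/n$.

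For a sink $s$ and a source $s'$, let $c(s,s')$ be the minimum of $w''(vs')$ over the arcs $v\to u$ reserved by $s$. None of these weights has been examined. So the $c(s,s')$ are independent, and each is dominated by an exponential variable of mean $1/t$. By Theorem \ref{thm:known}$(iii)$ we can match the sinks to the sources at expected cost at most $2/t$. For each matched pair $s,s'$, replace the minimising arc $v\to u$ by the edges $su$ and $vs'$. We get a $2$-factor whose new edges have expected $w''$-weight at most $12t/\theta+2/t=O(\theta^{-1/2})$. Markov's inequality and Theorem \ref{thm:known}$(i),(ii)$ now give $\tau\le\tau_\theta/(1-\eta)+O(\theta^{-1/4})$.
\end{proof}

The following lemma supplies the light edges along which we shall move between layers.

\begin{lemma}\label{lem:map}
Let $\ell\ge2$ and $g\ge2\ell^2$ be integers. Give $Q^g$ random weights, and let $o\in Q^g$ be an independent uniform vertex. There are a number $p\ge1-1/\ell$ and a random injective partial map $\sigma$ from $Q^g$ to itself such that:
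\begin{enumerate}[$(P1)$]
\item whenever $\sigma(x)$ is defined, $x\sigma(x)$ is an edge of weight at most $2\ell^2/g$, and $\sigma(x)$ is closer to $o$ than $x$ is;
\item every $x$ lies in the domain of $\sigma$ with probability $p$, and in its range with probability $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form a bipartite graph on two copies of $\{0,1\}^g$. Join $x$ in the first copy to $x'$ in the second if $xx'$ is an edge of weight at most $2\ell^2/g$ and $x'$ is closer to $o$ than $x$ is. Every degree is distributed as $X\sim\mathrm{Bin}(g,\ell^2/g)$, and $\E(X-\ell^2)_+=\frac12\E|X-\ell^2|\le\ell/2$. So we can reduce the maximum degree to at most $\ell^2$ while keeping at least $(\ell^2-\ell)2^g$ edges in expectation. By K\H{o}nig's edge colouring theorem, the expected size of a maximum matching is at least $(1-1/\ell)2^g$. Let $\sigma$ be a uniformly chosen maximum matching. Its law is invariant under translations of the cube, which gives $(P2)$.
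\end{proof}

\subsection{Properties of the cube}

\begin{lemma}\label{lem:hall}
Let $b\ge100$ and let $T\subseteq Q^b$ be balanced. If every ball of radius $4$ contains at most $b/100$ vertices of $T$, then $Q^b-T$ has a perfect matching.
\end{lemma}

\begin{proof}
Suppose not. By Hall's theorem there are sets $S,S'$ in opposite classes of $Q^b-T$ such that $|S'|<|S|$ and all neighbours of $S$ lie in $S'\cup T$. The complements of $S'$ and of $S$ in their classes of $Q^b-T$ form another such pair. So we may assume that $X=S\cup S'$ has at most $2^{b-1}$ vertices.

Let $t$ be the number of edges between $S$ and $T$, and let $S_0$ be the set of vertices of $S$ with a neighbour in $T$. Then $t\le b|S_0|/100$. The number of edges leaving $X$ is
\[
B=t+b|S'|-(b|S|-t)<2t\le b|S_0|/50 .
\]
In particular $S_0\ne\emptyset$. The edge-isoperimetric inequality for the cube \cite{Har} gives $|X|\le B$.

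Start at a uniform vertex of $S_0$ and flip three distinct uniformly random coordinates, one after another. Each step traverses a given edge in a given direction with probability at most $1/(b|S_0|)$. So the walk stays in $X$ with probability at least $1-3/50$. On the other hand, at most $b^2/100$ vertices of $S_0$ lie at distance $3$ from a given vertex $v$, because each of them is adjacent to a vertex of $T$ within distance $4$ of $v$. Hence the walk ends in $X$ with probability at most
\[
|X|\cdot\frac{b^2/100}{|S_0|\binom b3}\le\frac{b^3}{5000\binom b3}<\frac12 ,
\]
a contradiction.
\end{proof}

Fink \cite{Fink} proved that for every $b\ge2$ and every pairing $\Pi$ of $V(Q^b)$, there is a perfect matching $R$ of $Q^b$ such that $\Pi\cup R$ is a single cycle. We need the following consequence, which Gregor \cite{Gre} proved for partitions of a hypercube into subcubes.

\begin{lemma}\label{lem:fink}
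Let $\Gamma$ be a disjoint union of copies of $Q^b$, where $b\ge2$, and let $\Pi$ be a pairing of $V(\Gamma)$ such that $\Gamma\cup\Pi$ is connected. Then $\Gamma$ has a perfect matching $R$ such that $\Pi\cup R$ is a single cycle.
\end{lemma}

\begin{proof}
Choose $R$ so that the multigraph $\Pi\cup R$ has as few cycles as possible. Suppose that some cube meets two of these cycles. Deleting the edges of $R$ in this cube breaks the cycles that meet it into paths, whose endpoints define a pairing of the cube. Fink's theorem joins these paths into one cycle, contrary to the choice of $R$. So each cube lies in a single cycle, and connectivity finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Fix $C$ and consider any sequence of $C$-products $G$ with $d\to\infty$. The maximum degree of $G$ is at most $Cd$, and $d\le D\le Cd$. By \eqref{eq:relax} and Lemmas \ref{lem:local} and \ref{lem:tau},
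\[
\E\Bigl(\tau-\frac DN\TSP(G)\Bigr)_+\to0 .
\]
It therefore suffices to prove that for every fixed $0<\gamma<1/(2C)$ and all large $d$,
\begin{equation}\label{eq:goal}
\E\,\TSP(G)\le(\tau+O(\gamma))\frac ND .
\end{equation}
Constants implied by $O(\cdot)$ depend only on $C$, and $d$ is always assumed to be large in terms of $C$ and $\gamma$.

Let $q$ be the power of $2$ with $d^{0.05}\le q<2d^{0.05}$, and set
\[
k=\lceil d^{0.9}\rceil,\qquad a=300kq,\qquad b=100(k+2),
\]
\[
\ell_0=\lfloor d^{1/8}\rfloor,\qquad g_\ell=\Bigl\lfloor\frac{\gamma d}{10^5\ell^5}\Bigr\rfloor,\qquad m_1=\sum_{\ell=2}^{\ell_0}2\cdot10^4\ell^3g_\ell .
\]
Then $g_\ell\ge2\ell^2$ for $2\le\ell\le\ell_0$, and $m:=m_1+a+b\le\gamma d$.

We \emph{reserve} $m$ factors that have perfect matchings. In each of them we fix a perfect matching, and label the two endpoints of every matching edge by $0$ and $1$. Let $G'$ be the product of the other factors. If only the matching edges are kept in the reserved factors, then $G$ falls into disjoint copies of $G'\bx Q^{m_1}\bx Q^a\bx Q^b$.

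\begin{definition}
A \emph{$(\delta,\nu,\kappa)$-forest} of a graph $\Gamma$ is a random forest $F$ of $\Gamma$, depending on the weights of $\Gamma$ and on additional independent randomness, such that:
\begin{enumerate}[$(i)$]
\item $\Pr[y\text{ is a source}]+\Pr[y\text{ is a sink}]\le2\delta$ for every vertex $y$;
\item the expected number of paths is at most $\nu|\Gamma|$;
\item $\E\,w(F)\le\kappa|\Gamma|$.
\end{enumerate}
\end{definition}

Summing $(i)$ over $y$ shows that $\nu$ can always be replaced by $\min\{\nu,\delta\}$.

\subsection{Outline of the construction}

\textbf{Phase I:} We use the relaxation $\Phi_\theta$ to find a forest of $G'$ with nearly the right weight and with a small constant density of paths.

\textbf{Phase II:} We add $m_1$ reserved coordinates, a batch at a time. In each step we take independent copies of the current forest and join some of their paths by light edges between the copies. At the end, every vertex is an end with probability $O(2^{-d^{1/8}})$.

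\textbf{Phase III:} We add the remaining $a+b$ coordinates. The new layers are independent, so we can ensure that near \emph{every} vertex only a few layers contain an end.

\textbf{Phase IV:} We declare $O(Nd^{-4})$ vertices to be \emph{free}; the weights of the edges used at these vertices are negligible. We move all the ends into the free set.

\textbf{Phase V:} The free set is a union of copies of $Q^b$. We correct the parity imbalance in each copy and close a Hamilton cycle using Lemmas \ref{lem:hall} and \ref{lem:fink}.

Ends are moved by adding one edge and deleting another, as in P\'osa's rotations \cite{Posa}. Attaching exceptional vertices by such moves through a small set, in which edges can be spent generously, is a device used for $\mathcal G(n,p)$ by Ferber, Krivelevich, Sudakov and Vieira \cite{FKSV}. Decompositions of the cube into parallel layers are also used in \cite{CEGKO}.

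\subsection{Phase I}

Put $\nu=\gamma^4$, $\theta=10/\nu$ and $M=\lceil\max\{C,8\theta/\nu\}\rceil$. A factor $G_i$ of $G'$ with more than $M$ vertices is a path or a cycle. Cut it into paths with at most $M$ vertices by deleting at most $2|G_i|/M$ edges. Let $H_0$ be the resulting spanning subgraph of $G'$. Its components have at most $M^{d-m}$ vertices, and it misses at most $2d|G'|/M$ edges of $G'$.

\begin{claim}\label{cl:start}
$H_0$ has a $(1,\nu,\kappa_0)$-forest with $\kappa_0=(\tau+O(\gamma))/D$.
\end{claim}

\begin{proof}
The average degree $D'$ of $G'$ satisfies $D'\ge(1-C\gamma)D\ge d/2$. Take the $2$-matching attaining $\Phi_\theta(G')$. By Lemmas \ref{lem:local} and \ref{lem:tau}, its expected weight is at most $(\tau+o(1))|G'|/D'$, and in expectation it has at most $3|G'|/\theta$ path components and $o(|G'|)$ cycles. Delete one edge from each cycle and all edges outside $H_0$, and orient the paths. Each edge is cheap with probability $\theta/D'$, so the expected number of paths per vertex is at most $3/\theta+o(1)+4\theta/M\le\nu$.
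\end{proof}

\subsection{Phase II}

The following claim is the main step of the proof. It makes no assumption on the graph $\Gamma$.

\begin{claim}\label{cl:step}
Let $\ell\ge2$, $g\ge2\ell^2$ and $2^{-\ell}\le\delta\le1$. If $\Gamma$ has a $(\delta,\nu',\kappa)$-forest, then $\Gamma\bx Q^{2\ell g}$ has a
\[
\Bigl(\bigl(1-10^{-4}\ell^{-2}\bigr)\delta,\ \ \nu',\ \ \kappa+2\ell^3\nu'/g\Bigr)\text{-forest}.
\]
\end{claim}

\begin{proof}
Reversing all arcs with probability $1/2$, we may assume that the given forest has the same law as its reversal. Let $\xi(y)\le\delta$ be the probability that $y$ is a sink; this is also the probability that $y$ is a source. Let $P(y,y')$ be the probability that $y'$ is the predecessor of $y$. The matrix $P$ is symmetric and its row sums are at most $1$. Place an independent copy $F_x$ of the forest in each layer $\Gamma\times\{x\}$, $x\in Q^{2\ell g}$.

Split the new coordinates into $2\ell$ groups $I_{i,j}$ of size $g$, where $1\le i\le\ell$ and $j\in\{0,1\}$. Choose a uniform $o\in Q^{2\ell g}$. For each group, apply Lemma \ref{lem:map} in every copy of $Q^g$ obtained by varying the coordinates of that group, using the restriction of $o$ to the group. This gives injective partial maps $\sigma_{i,j}$ on the vertices of $\Gamma\bx Q^{2\ell g}$. They are independent of each other and of the $F_x$, and each of them decreases the distance from the layer index to $o$. Note that $p\ge1/2$ and $p^{\ell-1}\ge1/4$.

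\medskip
\textbf{(Routes)} Fix a set $\mathcal L\subseteq\{0,1\}^\ell$ of $\lfloor1/\delta\rfloor$ \emph{labels}, so that $1/2\le|\mathcal L|\delta\le1$. We use one further label $*=(0,\dots,0)$, of length $\ell-1$. Given a vertex $v_0$ and a label $c$, define successively, as long as this is possible,
\[
u_i=\sigma_{i,c_i}(v_{i-1}),\qquad v_i=\text{the predecessor of }u_i .
\]
If $v_0$ is a sink, we call the following sequences \emph{routes}:
\begin{itemize}
\item for $c\in\mathcal L$, the sequence $v_0u_1v_1\dots v_{\ell-1}u_\ell$, provided that it is defined and $u_\ell$ is a source;
\item for $c=*$, the sequence $v_0u_1v_1\dots$ stopped at the first $u_i$ that is a source, or at $v_{\ell-1}$ if there is no such $u_i$, provided that it is defined up to that point.
\end{itemize}
Each step changes a coordinate in a new group, so $v_0,u_1,u_2,\dots$ lie in distinct layers. All the maps involved are injective. Hence a route is determined by its label, one of its vertices, and the position of that vertex in the sequence.

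To \emph{switch} along a route is to add its arcs $v_{i-1}\to u_i$ and to delete its arcs $v_i\to u_i$. Activate each pair $(v_0,c)$ independently with probability $\alpha=1/(120\ell^2)$. Switch along every active route that is vertex-disjoint from all other active routes.

All in-degrees and out-degrees remain at most $1$. Old arcs stay inside a layer and new arcs move towards $o$, so no directed cycle appears, and the result is a forest. No new source is created, so the number of paths does not increase. Every switched route starts at its own sink and adds at most $\ell$ edges, each of weight at most $2\ell^2/g$. This gives the second and third parameters in the claim.

\medskip
\textbf{(Conflicts)} We show that, given that a pair $(v_0,c)$ is active and defines a route $\rho$, this route is switched with probability at least $0.9$. Condition further on all the maps $\sigma_{i,j}$ and on the forests in the layers visited by $\rho$. The forests in the other layers keep their original joint law. Another route $\rho'$ meeting $\rho$ is determined by its label $c'$, a common vertex, and the position of that vertex in $\rho'$. There are at most $4\ell^2$ choices for the last two.

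Suppose that $c'\in\mathcal L$ and $c'\ne c$. The indices of the first and last layers of $\rho'$ differ in exactly $\ell$ coordinates, one in each $I_{i,c'_i}$. No two layers of $\rho$ differ in this way. So $\rho'$ starts or finishes in a layer not visited by $\rho$.

Trace $\rho'$ backwards from the common vertex, exposing the forests one layer at a time. If its first layer is not a layer of $\rho$, then its first vertex is known before that layer is exposed, and it is a sink with probability at most $\delta$. Otherwise, trace $\rho'$ forwards from the common vertex. Its last layer is then unexposed when it is reached, and the last vertex is a source with probability at most $\delta$. In all, $\rho'$ exists with probability at most $\delta$.

For $c'\in\{c,*\}$ we bound this probability by $1$. So the expected number of other active routes meeting $\rho$ is at most $4\ell^2\alpha(|\mathcal L|\delta+2)\le0.1$, as required.

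\medskip
\textbf{(Sinks)} Fix a vertex $v=(y,x)$ and let $\zeta=(P^{\ell-1}\xi)(y)\le\delta$. Each step of a route uses a new map and a new layer. This gives the following three facts.
\begin{enumerate}[$(O1)$]
\item For each $c\in\mathcal L$, a route with label $c$ starts at $v$ with probability $\xi(y)p^\ell\zeta$.
\item A route with label $*$ starts at $v$ with probability at least $\xi(y)p^{\ell-1}$.
\item The vertex $v$ is the vertex $v_{\ell-1}$ of a route with label $*$ with probability $p^{\ell-1}\zeta$.
\end{enumerate}
For $(O3)$ we trace the route backwards from $v$ and use the symmetry of $P$.

The vertex $v$ stops being a sink if a route starting at $v$ is switched, and at most one such route is switched. It becomes a new sink only through an active route as in $(O3)$. Hence the probability that $v$ is a sink after the switches is at most
\[
\xi(y)\Bigl(1-0.9\,\alpha\bigl(p^{\ell-1}+|\mathcal L|p^\ell\zeta\bigr)\Bigr)+\alpha p^{\ell-1}\zeta .
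\]
The factor multiplying $\xi(y)$ is nonnegative, so we may replace $\xi(y)$ by $\delta$. Since $|\mathcal L|\delta p\ge1/4$ and $\zeta\le\delta$, the probability is at most
\[
\delta-\alpha p^{\ell-1}\bigl(0.9\,\delta+0.225\,\zeta-\zeta\bigr)\le\delta-\frac{\alpha p^{\ell-1}\delta}{8}\le\Bigl(1-\frac\alpha{32}\Bigr)\delta .
\]
The probability that $v$ is a source is still at most $\delta$. As $\alpha/64\ge10^{-4}\ell^{-2}$, the claim follows.
\end{proof}

\begin{claim}\label{cl:iterate}
$H_0\bx Q^{m_1}$ has a $(2^{1-\ell_0},\nu,\kappa_1)$-forest with $\kappa_1=(\tau+O(\gamma))/D$.
\end{claim}

\begin{proof}
Start from Claim \ref{cl:start}. For $\ell=2,\dots,\ell_0$ in turn, apply Claim \ref{cl:step} exactly $10^4\ell^2$ times, with $g=g_\ell$ and $\nu'=\min\{\nu,2^{2-\ell}\}$, beginning with $\delta=2^{2-\ell}$. We have $1/4\le(1-1/t)^t\le1/2$ for $t\ge2$. So $\delta$ stays at least $2^{-\ell}$ during these applications, and is at most $2^{1-\ell}$ after them. The number of coordinates added is $m_1$. The total increase of $\kappa$ is
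\[
\sum_{\ell=2}^{\ell_0}10^4\ell^2\cdot\frac{2\ell^3\min\{\nu,2^{2-\ell}\}}{g_\ell}
=O\Bigl(\frac{\sqrt\nu}{\gamma d}\sum_{\ell\ge2}\ell^{10}2^{-\ell/2}\Bigr)=O\Bigl(\frac\gamma D\Bigr).\qedhere
\]
\end{proof}

\subsection{Phase III}

The graph $G$ has a spanning subgraph $G^-=H\bx Q^a\bx Q^b$, where $H$ is a disjoint union of copies of $H_0\bx Q^{m_1}$. Each component of $G^-$ has at most $M^d$ vertices. From now on a \emph{layer} is a set $V(H)\times\{x\}\times\{s\}$, and distances between vertices are measured in $G^-$. We want a forest $F$ of $G^-$ whose arcs lie inside layers and which has the following properties.
\begin{enumerate}
\item[III.1] For every vertex $v$, at most $k$ layers contain an end of $F$ within distance $2000$ of $v$.
\item[III.2] For every edge $e$ of $H$ and every $x\in Q^a$, the sum of $\chi(s)$ over those $s$ for which $F$ uses the copy of $e$ in layer $(x,s)$ has absolute value at most $2^{2b/3}$.
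\end{enumerate}

\begin{claim}\label{cl:sparse}
There is a random forest $F$ with all arcs inside layers which always satisfies III.1 and III.2, and for which $\E\,w(F)\le(\tau+O(\gamma))N/D$.
\end{claim}

\begin{proof}
Claim \ref{cl:iterate} gives a random forest of $H$. Place independent copies of it in all layers.

The expected number of ends within distance $2000$ of a given vertex is at most $2^{2-\ell_0}(Cd+1)^{2000}\le2^{-d^{1/8}/2}$. By Lemma \ref{lem:tail}, III.1 fails at this vertex with probability at most $2^{-d^{1.025}/2}$. The sum in III.2 has $2^b$ independent terms. It has mean zero, because the layers are identically distributed. By Hoeffding's inequality, III.2 fails for given $e$ and $x$ with probability at most $2\exp(-2\cdot2^{b/3})$.

Both properties can be checked separately in each component of $G^-$. By a union bound, a given component violates one of them with probability at most $e^{-d}$. In particular, every component has some forest with arcs inside layers that satisfies both. Use such a forest in every component where the random one fails. This adds at most $e^{-d}N$ to the expected weight.
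\end{proof}

The remaining two phases are deterministic. They show that for every such $F$, the graph $G$ has a Hamilton cycle with $O(Nd^{-4})$ edges outside $F$. All weights are at most $1$, so this implies \eqref{eq:goal}.

\subsection{Phase IV}

We define the free set by parity checks, as for a Hamming code. Split the coordinates of $Q^a$ into $100$ blocks of size $3kq$. In each block, label the coordinates by the $q$ elements of $\mathbb F_2^{\log_2q}$, using each element $3k$ times. The \emph{syndrome} of $x\in Q^a$ in a block is the sum of the labels of those coordinates of the block in which $x$ equals $1$. The block is \emph{wrong} for $x$ if this syndrome is not zero.

Call $x$ \emph{free} if at most one block is wrong, and in that case put $h(x)=0$. Otherwise let $h(x)$ be the number of wrong blocks minus one. A vertex $(y,x,s)$ has \emph{height} $h(x)$, and is free if $x$ is. The syndromes of a uniform $x$ are independent and uniform. So the set $U$ of free vertices satisfies
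\begin{equation}\label{eq:U}
|U|\le100q^{-99}N=O(Nd^{-4}).
\end{equation}

A \emph{down-move} from a non-free $x$ flips a coordinate of the first wrong block whose label equals the syndrome of that block. It corrects this block and lowers $h$ by one. There are $3k$ down-moves from $x$, and we number them. The \emph{$t$th descent} from $x$ makes the $t$th down-move repeatedly until it reaches a free point, which takes $h(x)\le99$ steps. The $3k$ descents from $x$ meet only in $x$, since they differ in the first wrong block of $x$, which is never changed again. A down-move from a vertex $(y,x,s)$ keeps $y$ and $s$ fixed.

Put a \emph{token} on every non-free source of $F$ and on every non-free sink of $F$, so that a non-free one-vertex path receives two tokens. A \emph{trajectory} of a token at $v_0$ is a sequence $v_0u_1v_1\dots v_{r-1}u_r$ in which $u_i$ is obtained from $v_{i-1}$ by a down-move, $v_i$ is the predecessor of $u_i$ in $F$, and $u_r$ is free. It has fewer than $200$ edges. We say that it \emph{enters} $u_1,\dots,u_r$.

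\begin{claim}\label{cl:route}
One can choose a trajectory for every token so that no vertex is entered twice.
\end{claim}

\begin{proof}
For a token at $(y,x,s)$, try to follow each of the $3k$ descents from $x$. An attempt fails only if it enters a source of $F$. Different attempts enter different layers, so by III.1 at most $k$ of them fail. Send a flow of $1/(2k)$ along each of $2k$ successful ones.

Fix a vertex $u$. By III.1, the trajectories entering $u$ start in at most $k$ layers. Given the starting layer, at most one descent passes through the layer of $u$. Tracing backwards along it determines the starting vertex, which carries at most two tokens. So the flow entering $u$ is at most $2k/(2k)=1$.

Consider the acyclic network whose nodes are the tokens and the vertices of $G$. A token at $v$ has arcs to the down-moves of $v$. A non-free vertex with a predecessor $v$ also has arcs to the down-moves of $v$. Every token has supply $1$, every vertex has capacity $1$, and flow leaves the network at free vertices. We have found a feasible flow. Hence there is an integral one, and it gives the required trajectories.
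\end{proof}

Delete all arcs of $F$ in free layers. Along each chosen trajectory, add the edges $v_{i-1}u_i$ and delete the arcs $v_i\to u_i$. Let $F'$ be the resulting undirected graph. The added edges are distinct, since their lower endpoints are distinct. Call the free vertices that were entered \emph{terminals}.

\begin{claim}\label{cl:paths}
Apart from isolated free vertices, $F'$ consists of paths whose endpoints are the terminals and whose inner vertices are exactly the non-free vertices. At most $99|U|$ edges of $F'$ lie outside $F$.
\end{claim}

\begin{proof}
In $F'$, non-free vertices have degree $2$, terminals have degree $1$, and the other free vertices have degree $0$. Suppose that $F'$ has a cycle, and take a vertex of least height on it. Follow the surviving arcs of $F$ forwards from this vertex for as long as possible. We stay on the cycle and in one layer. We stop at a vertex which was a sink of $F$ or whose outgoing arc was deleted. In either case an added edge leads from it to a vertex of smaller height, a contradiction. Finally, each trajectory has its own terminal and adds at most $99$ edges.
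\end{proof}

Let $Z=H\bx Q^a$. For $z\in V(Z)$, call $Q_z=\{z\}\times Q^b$ a \emph{column}. Let $Z_0$ be the subgraph of $Z$ induced by the $z=(y,x)$ with $x$ free, so that $U$ is the union of the columns $Q_z$ with $z\in V(Z_0)$. Every edge of $F'$ has the form $(z,s)(z',s)$ with $zz'\in E(Z)$. Put
\[
f(zz')=\sum_{s:\ (z,s)(z',s)\in F'}\chi(s).
\]
We record two properties for the last phase.
\begin{enumerate}
\item[IV.1] Each column contains at most $2^bd^{-1000}$ terminals, and at most $k$ of them lie in any ball of radius $4$ of the column.
\item[IV.2] $|f(e)|\le2\cdot2^bd^{-1000}$ for every $e\in E(Z)$.
\end{enumerate}

\begin{claim}
Properties IV.1 and IV.2 hold.
\end{claim}

\begin{proof}
Let $S_z$ be the set of those $s$ for which $(z,s)$ lies on a chosen trajectory. Such a trajectory starts at an end within distance $200$ of $(z,s)$ whose last coordinate is also $s$. By III.1, every ball of radius $1800$ in $Q^b$ contains at most $k$ points of $S_z$. Averaging over all these balls gives $|S_z|\le k2^b/\binom b{1800}\le2^bd^{-1000}$. This proves IV.1.

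If $z$ and $z'$ are both free, then $f(zz')=0$. Otherwise $F$ and $F'$ can differ on the edge $(z,s)(z',s)$ only when $s\in S_z$. The signed sum for $F$ is either zero or bounded by III.2, and $2^{2b/3}\le2^bd^{-1000}$. This proves IV.2.
\end{proof}

\subsection{Phase V}

For an integer function $\psi$ on $E(Z)$, write $\partial\psi(z)=\sum_{e\ni z}\psi(e)$. Let $\beta=\partial f$, so that $\beta(z)=\sum_s\chi(s)\deg_{F'}(z,s)$. If $z$ is not free, then all these degrees equal $2$ and $\beta(z)=0$. If $z$ is free, then $\beta(z)$ is the sum of $\chi$ over the terminals of $Q_z$. We first show that this imbalance can be cancelled without leaving the free set.

\begin{claim}\label{cl:flow}
The graph $G[U]$ is connected. Moreover, there is an integer function $\psi$ supported on $E(Z_0)$ such that $\partial\psi=\beta$ and $|\psi(e)|\le2^bd^{-500}$ for all $e$.
\end{claim}

\begin{proof}
Two free points of $Q^a$ at distance $t$ are joined by a walk of length at most $t+4$ through free points. Indeed, first correct the wrong block of each point, if there is one, by one flip. Then pass from one corrected point to the other, one block at a time.

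Consider the product of the $a$ reserved factors that give $Q^a$. It is partitioned into copies of $Q^a$, one for each choice of matching edges, and the free points of each copy are connected. Suppose that two choices differ in only one factor, where the two matching edges are joined by an edge. Then the two copies contain adjacent points whose other coordinates all have label $0$. These points have at most one nonzero coordinate, so they are free. As the factors are connected, the free points of this product induce a connected graph. The graph $G[U]$ is the product of that graph with the other $d-a$ factors, and so it is connected.

For $z=(y,x)$ put $h(z)=h(x)$ and $\bar z=(y,\bar x)$, where $\bar x$ is the last point of the first descent from $x$, and $\bar x=x$ if $x$ is free. Since $\beta$ vanishes outside $Z_0$,
\begin{equation}\label{eq:project}
\beta=\sum_z\beta(z)(-1)^{h(z)}\one_{\bar z}
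=\sum_{zz'\in E(Z)}f(zz')\Bigl((-1)^{h(z)}\one_{\bar z}+(-1)^{h(z')}\one_{\bar z'}\Bigr).
\end{equation}

For every edge $e=zz'$ of $Z$ there is a walk $W_e$ in $Z_0$ from $\bar z$ to $\bar z'$ whose length is at most $203$ and has the parity of $h(z)+h(z')+1$. If $e$ changes the $H$-coordinate, take the edge $\bar z\bar z'$. Otherwise $\bar x$ and $\bar x'$ are at distance at most $199$, and we use the first paragraph of the proof. The parity is then right because $Q^a$ is bipartite.

Put alternating signs on the steps of $W_e$, starting with $(-1)^{h(z)}$. This defines a function $\psi_e$ for which $\partial\psi_e$ is the expression in large brackets in \eqref{eq:project}. Hence $\psi=\sum_ef(e)\psi_e$ satisfies $\partial\psi=\beta$. The walk $W_e$ stays within distance $302$ of $z$, so a given edge lies on $W_e$ for at most $(Cd+1)^{310}$ edges $e$. The bound on $\psi$ now follows from IV.2.
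\end{proof}

Suppose that two distinct columns are joined by an edge of $G$. This edge changes only one factor. Flipping, in both endpoints, any of the column coordinates that belong to other factors gives further edges between the same two columns. So there are subcubes of dimension $b-1$, one in each column, which are matched isomorphically by edges of $G$. In particular, a column is adjacent in $G$ to at most $2Cd$ others.

We now choose a matching $J$ in $G[U]$ that avoids the terminals and consists of the following edges.
\begin{enumerate}[(a)]
\item For every $e=zz'\in E(Z_0)$, we take $|\psi(e)|$ edges $(z,s)(z',s)$ with $\chi(s)=-\operatorname{sign}\psi(e)$.
\item For every two free columns that are adjacent in $G$, we take two edges $uu'$ and $vv'$, where $uv$ is an edge of one column and $u'v'$ is an edge of the other.
\end{enumerate}
Call a vertex \emph{covered} if it is a terminal or lies on an edge already chosen. We make the choices greedily, taking the two edges in (b) together. We require each newly covered vertex to be at distance more than $8$ from all previously covered vertices of its column. At any time a column has at most
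\[
2^bd^{-1000}+Cd\cdot2^bd^{-500}+4Cd\le2^bd^{-400}
\]
covered vertices. Each choice has at least $2^{b-1}$ candidates for its first edge, and at most $2(b+1)^9\cdot2^bd^{-400}$ of them come within distance $9$ of a covered vertex in one of the two columns. So the greedy procedure succeeds.

Let $T_z$ be the final set of covered vertices of a free column $Q_z$. In the sum of $\chi$ over $T_z$, the terminals contribute $\beta(z)$, the edges in (a) contribute $-\partial\psi(z)$, and the edges in (b) contribute $0$. Hence $T_z$ is balanced. By IV.1 and the spacing rule, every ball of radius $4$ in $Q_z$ contains at most $k+2=b/100$ vertices of $T_z$. By Lemma \ref{lem:hall}, $Q_z-T_z$ has a perfect matching.

Let $\Pi$ be the pairing of $U$ that consists of these perfect matchings, the edges of $J$, and the pairs of terminals joined by paths of $F'$. By Claim \ref{cl:flow} and (b), the free columns together with $\Pi$ form a connected graph. Lemma \ref{lem:fink} gives a perfect matching $R$ of the free columns such that $\Pi\cup R$ is a single cycle through $U$. Replace each pair of terminals in $\Pi$ by its path in $F'$. By Claim \ref{cl:paths}, the result is a Hamilton cycle of $G$.

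At most $|U|$ edges of this cycle lie outside $F'$. By Claim \ref{cl:paths} and \eqref{eq:U}, at most $100|U|=O(Nd^{-4})$ of its edges lie outside $F$. Together with Claim \ref{cl:sparse}, this proves \eqref{eq:goal} and completes the proof of Theorem \ref{thm:main}.\hfill$\square$

\section{Concluding remarks}

The uniform distribution is not essential. Theorem \ref{thm:main} holds for every fixed nonnegative weight distribution with finite variance and with $\Pr[w\le t]=(1+o(1))t$ as $t\to0$, for example the exponential one. To see this, write the new weights as $\varphi(w(e))$, where $w(e)$ is uniform and $\varphi$ is nondecreasing with $\varphi(t)/t\to1$ as $t\to0$. For fixed $\theta$ we have $D\varphi(t)\ge(1-o(1))\min\{\theta,Dt\}$ uniformly in $t$. So every tour costs at least $(1-o(1))\Phi_\theta(G)N/D$. In the other direction, all edges of our tour have uniform weight $o(1)$, apart from $O(Nd^{-4})$ edges in expectation. By the Cauchy--Schwarz inequality, these exceptional edges cost $O(\sqrt{Nd^{-4}\cdot Nd})=o(N/d)$ in expectation.

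We used perfect matchings of the factors to find the cubes $Q^m$, and so our theorem does not cover tori all of whose sides are odd. We expect the same asymptotic formula to hold for them. It would also be interesting to determine the order of the error term in Theorem \ref{thm:cube}. Phases III--V lose only $O(Nd^{-4})$, so the question concerns the first two phases.

Finally, our argument relies on the product structure, which provides many independent copies of one random forest. For spanning trees a mild expansion assumption suffices \cite{BFM}. It is natural to ask which expansion conditions on a $d$-regular graph with $N$ vertices force its optimal tour to have weight $(\tau+o(1))N/d$.

\end{document}
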